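\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\II}{\mathcal{I}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\DDb}{\overline{\mathcal{D}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dual}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Global uniqueness for the non-abelian X-ray transform\\
with rough complex coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a compactly supported $GL(n,\C)$ connection and Higgs field in the
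plane are determined, up to gauge, by their non-abelian X-ray transform if their
entries are bounded and measurable, or belong to $H^s$ for some $s>0$. No
smallness, continuity or unitarity is assumed, and a set of directions of positive
measure suffices. We also treat the attenuated transform of tensor fields and
higher dimensions. Uniqueness fails for every $s<0$.
\end{abstract}

%=====================================================================
\section{Introduction}
%=====================================================================
In this paper we recover rough coefficients of the matrix transport equation
\begin{align}\label{eq:model}
  \theta\cdot\nabla U+a(z,\theta)U=0,\qquad
  a(z,\theta):=A_1(z)\theta_1+A_2(z)\theta_2+\Phi(z),
\end{align}
from its scattering data. Here $z=(x,y)\in\R^2$ and
$\theta=(\cos\varphi,\sin\varphi)$. The connection $A=(A_1,A_2)$ and the Higgs
field $\Phi$ take values in $\C^{n\times n}$. Our standing assumption is that they
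are square integrable and vanish outside a disc $B=\{|z|<R\}$. For every $\theta$,
equation~\eqref{eq:model} is a linear ordinary differential equation with
integrable coefficients on almost every line of direction $\theta$. Let $U$ be the
solution which equals $\Id$ before the line enters $B$, and let $S$ be its value
after the line has left $B$. The map $(A,\Phi)\mapsto S$ is the \emph{non-abelian
X-ray transform}. Two pairs $(A^1,\Phi^1)$ and $(A^2,\Phi^2)$ have the same
transform if
\begin{align}\label{eq:gauge}
  \nabla g=gA^2-A^1g,\qquad \Phi^1g=g\Phi^2,\qquad g=\Id\ \text{ outside } B
\end{align}
for some invertible matrix function $g$. The inverse problem asks for the converse.

The problem arises in inverse scattering for Yang--Mills potentials
\cite{Eskin,Novikov} and in polarimetric neutron tomography \cite{Desai}. In the
latter, $\Phi$ is a magnetic field inside a sample. Such fields are discontinuous
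at material interfaces, and they need not be small.

The first uniqueness theorems, due to Vertgeim \cite{Vertgeim} and Sharafutdinov
\cite{Sharafutdinov}, concern small coefficients (see also \cite{FinchUhlmann}).
Novikov \cite{Novikov} proved global uniqueness for regular coefficients in
dimension at least three and local uniqueness in the plane. He also showed that
planar uniqueness can fail without compact support. Eskin \cite{Eskin} settled the
planar problem for $C^\infty$ pairs with compact support. For smooth pairs on
simple surfaces, uniqueness is due to Paternain, Salo and Uhlmann \cite{PSU} in the
unitary case and to Paternain and Salo \cite{PS} for $GL(n,\C)$. A recent extension
to asymptotically hyperbolic surfaces is \cite{EG}. The stability estimate of
Monard, Nickl and Paternain \cite{MNP} for skew-symmetric fields has constants which
depend on $C^1$ norms. These global results all use regularity of the
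coefficients, either in energy identities or in the construction of holomorphic
matrix integrating factors \cite{Eskin,BP}. Desai, Lionheart, Sales, Strobl and
Schmidt \cite[Section~4]{Desai} point out that, for less smooth coefficients,
uniqueness is known only under a smallness assumption.

We remove this assumption. Our main result, Theorem~\ref{thm:main}, has the
following consequence (Corollary~\ref{cor:plane}).
\begin{quote}\itshape
Let $s>0$. Suppose that two compactly supported pairs have entries in
$L^\infty(\R^2)+H^s(\R^2)$, and that their transforms agree for a set of directions
of positive measure. Then \eqref{eq:gauge} holds. In particular, if $A^1=A^2=0$,
then $\Phi^1=\Phi^2$.
\end{quote}
The statement is false for every $s<0$. At the endpoint $s=0$ we need an additional
bound on line integrals, see \eqref{eq:adm}. We do not know whether that bound can
be dropped.

As in \cite{Novikov,Eskin}, we replace $e^{i\varphi}$ by a complex parameter
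$\lambda$ in the unit disc, which makes the transport operator elliptic. We do not
construct integrating factors. Instead, we factor the operator into a forward and a
backward Volterra part, in the spirit of Gohberg and Krein \cite{GK}. The remainder
is a Hilbert--Schmidt operator, and for almost every direction it stays so as
$\lambda$ approaches the circle. The reason is the gain of half a derivative known
from velocity averaging \cite{GLPS}. A Fredholm determinant and the Luzin--Privalov
theorem then produce compactly supported solutions for all $|\lambda|<1$
(Section~\ref{sec:technical}). To return to the circle, we combine a curvature
identity for $\log(1+|v|^2)$, of the kind used in value distribution theory, with
renormalization in the sense of DiPerna and Lions \cite{DL}
(Section~\ref{sec:boundary}). Section~\ref{sec:examples} contains applications and
the counterexample.

For scalar attenuations, the use of a boundary uniqueness theorem to handle limited
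sets of directions goes back to Novikov \cite{NovikovArk}. There the integrating
factors are explicit exponentials, which have no counterpart for matrices.
Ilmavirta and Railo \cite{IR} treat transforms with continuous matrix weights and
piecewise constant sources. For the coefficients considered here the weight is in
general discontinuous, and our sources are arbitrary $L^2$ functions.

%=====================================================================
\section{Mathematical setting and main results}
%=====================================================================
We write $\alpha\lesssim\beta$ if $\alpha\le C\beta$ with $C$ independent of the
variables under consideration. Inner products are linear in the first argument,
matrices carry the operator norm, and $\D$ is the open unit disc. We identify a
direction $\theta$ with the point $e^{i\varphi}\in\partial\D$. The Fourier variables
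dual to $(x,y)$ are $(\xi,\eta)$.

%---------------------------------------------------------------------
\subsection{Boundary uniqueness and determinants}
%---------------------------------------------------------------------
We use the following classical facts. See \cite{Koosis} for (i) and (ii),
\cite[Chapter~9]{Simon} for (iii), and \cite[Chapter~4]{AIM} for (iv).

\begin{theorem}\label{thm:classical}
\begin{enumerate}
\item[(i)] (Luzin--Privalov) A holomorphic function on $\D$ with nontangential
limit zero on a set of positive measure vanishes identically.
\item[(ii)] Let $h$ be holomorphic on $\D$. If the circular means of $\log^+|h|$ are
bounded, then $h$ has radial limits almost everywhere. If the means of $|h|^2$ are
bounded, then $h$ is the Poisson integral of these limits, and their Fourier
coefficients of negative index vanish.
\item[(iii)] The regularized determinant $K\mapsto\det_2(\Id+K)$ is continuous and
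holomorphic on the Hilbert--Schmidt class. It vanishes exactly when $\Id+K$ is not
invertible.
\item[(iv)] Let $\Im\mu\ne0$. The Cauchy transform associated with
$\partial_x+\mu\partial_y$ is bounded from $L^{4/3}(\R^2)$ to $L^4(\R^2)$, and its
gradient is bounded on $L^{4/3}(\R^2)$. It is a right inverse of
$\partial_x+\mu\partial_y$, and a left inverse on compactly supported functions.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:privalov}
Let $\XX,\YY$ be Hilbert spaces. For $\lambda\in\D$, let $K_\lambda$ be a
holomorphic family of Hilbert--Schmidt operators on $\XX$, and let
$J_\lambda:\XX\to\YY$ be a holomorphic family of bounded operators. Let
$E\subset\partial\D$ have positive measure. Suppose that for every $\lambda_0\in E$
there are operators $K_{\lambda_0}$, $J_{\lambda_0}$ such that, as
$\lambda\to\lambda_0$ nontangentially, $K_\lambda\to K_{\lambda_0}$ in the
Hilbert--Schmidt norm and $J_\lambda^*\to J_{\lambda_0}^*$ strongly. If
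\begin{align}\label{eq:common}
  \ker(\Id-K_\lambda)\cap\ker J_\lambda\ne\{0\}
\end{align}
for all $\lambda\in E$, then \eqref{eq:common} holds for all $\lambda\in\D$.
\end{lemma}
\begin{proof}
Suppose that \eqref{eq:common} fails at $\lambda_1\in\D$. The operator
$\Id-K_{\lambda_1}$ is Fredholm of index zero, and $J_{\lambda_1}$ is injective on its
kernel $\mathcal N$. Choose a finite rank operator $P:\YY\to\XX$ which maps
$J_{\lambda_1}\mathcal N$ bijectively onto a complement of the range of
$\Id-K_{\lambda_1}$, and which vanishes on $(J_{\lambda_1}\mathcal N)^\perp$. Then
$\Id-K_{\lambda_1}+PJ_{\lambda_1}$ is injective, hence invertible. Thus
\begin{align*}
  \Delta(\lambda):=\det\nolimits_2(\Id-K_\lambda+PJ_\lambda)
\end{align*}
is holomorphic and $\Delta(\lambda_1)\ne0$. Since $P$ has finite rank,
$PJ_\lambda\to PJ_{\lambda_0}$ in the Hilbert--Schmidt norm. By \eqref{eq:common},
$\Delta$ has nontangential limit zero at every $\lambda_0\in E$. This contradicts
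Theorem~\ref{thm:classical}(i).
\end{proof}

%---------------------------------------------------------------------
\subsection{Admissible directions and Sobolev spaces}
%---------------------------------------------------------------------
Set $V:=|A_1|+|A_2|+|\Phi|$ and $W:=V^{1/2}\in L^4(\R^2)$. We call a direction
$\theta$ \emph{admissible} for $(A,\Phi)$ if, for some exponent $r\in(1,\infty)$,
\begin{align}\label{eq:adm}
  \operatorname*{ess\,sup}_{z\in\R^2}\int_\R V(z+t\theta)^r\,dt<\infty.
\end{align}
Since $V$ has compact support, \eqref{eq:adm} then holds for all exponents in
$[1,r]$. For bounded pairs every direction is admissible.

Fix $r$ and put $\sigma:=1/(2r)<1/2$. For a slope $\mu_0\in\R$, let
$\HH^{\pm\sigma}=\HH^{\pm\sigma}_{\mu_0}$ be the spaces with norms
\begin{align*}
  \|w\|_{\HH^{\pm\sigma}}:=\|\omega^{\pm\sigma}\widehat w\|_{L^2},\qquad
  \omega(\xi,\eta):=1+|\xi+\mu_0\eta|.
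\end{align*}
They measure fractional regularity only along lines of slope $\mu_0$. We call
$\mu_0$ \emph{good} if the direction of $(1,\mu_0)$ satisfies \eqref{eq:adm} and
\begin{align}\label{eq:good}
  \mathcal E(\mu_0):=\int_{\R^2}|\eta|\,\omega^{2\sigma-2}
  \bigl(|\widehat A_1|^2+|\widehat A_2|^2+|\widehat\Phi|^2\bigr)\,d\xi\,d\eta<\infty.
\end{align}

\begin{lemma}\label{lem:good}
Almost every slope satisfies \eqref{eq:good}. If $\mu_0$ is good, then
multiplication by $W$ is bounded from $\HH^\sigma$ to $L^2$ and from $L^2$ to
$\HH^{-\sigma}$.
\end{lemma}
\begin{proof}
Since $2\sigma-2<-1$, the integral
$\int_\R|\eta|(1+|\xi+\mu_0\eta|)^{2\sigma-2}d\mu_0$ is a finite constant for
$\eta\ne0$. Hence $\mathcal E\in L^1(\R)$ by Plancherel's theorem.

The shear $y\mapsto y-\mu_0x$ turns $\HH^\sigma$ into $L^2(\R_y;H^\sigma(\R_x))$.
We have $H^\sigma(\R)\subset L^q(\R)$ for $1/q=1/2-\sigma$, and $2/q+1/r=1$.
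H\"older's inequality on each line and \eqref{eq:adm} give
$\int V|w|^2\lesssim\|w\|_{\HH^\sigma}^2$. The other bound follows by duality.
\end{proof}

The next lemma provides integrability with respect to the direction.

\begin{lemma}\label{lem:angular}
Let $0\le V_1\in L^2(\R^2)$ and $d(z,\theta):=\int_0^{2R}V_1(z-t\theta)\,dt$. For
almost every $z$, the function $e^{c\,d(z,\cdot)}$ is integrable on the circle for
every $c>0$.
\end{lemma}
\begin{proof}
The Fourier transform of $d(\cdot,\theta)$ at $k\in\R^2$ is
$\widehat V_1(k)\gamma(k\cdot\theta)$, where $\gamma(s):=\int_0^{2R}e^{-its}dt$
satisfies $|\gamma(s)|+|\gamma'(s)|\lesssim(1+|s|)^{-1}$. Furthermore,
$\int_{S^1}(1+|k\cdot\theta|)^{-2}d\theta\lesssim(1+|k|)^{-1}$. Thus
$\theta\mapsto\gamma(k\cdot\theta)$ has $L^2$ norm $\lesssim(1+|k|)^{-1/2}$ and $H^1$
norm $\lesssim(1+|k|)^{1/2}$. Its $H^{1/2}$ norm is therefore bounded uniformly in
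$k$, and $d\in L^2(\R^2;H^{1/2}(S^1))$. Since
$H^{1/2}(S^1)\subset\mathrm{VMO}(S^1)$, the John--Nirenberg inequality gives the
claim.
\end{proof}

%---------------------------------------------------------------------
\subsection{Volterra operators}
%---------------------------------------------------------------------
For $\lambda\in\overline\D\setminus\{\pm i\}$ define
\begin{align*}
  \mu:=i\,\frac{1-\lambda^2}{1+\lambda^2},\qquad
  \kappa:=\frac{2\lambda}{1+\lambda^2},\qquad
  L_\mu:=\partial_x+\mu\partial_y,\qquad
  a_\lambda:=A_1+\mu A_2+\kappa\Phi.
\end{align*}
Then $\Im\mu=(1-|\lambda|^4)/|1+\lambda^2|^2$. For $\lambda=e^{i\varphi}$ we have
$\mu=\tan\varphi$ and $L_\mu+a_\lambda=\kappa\,(\theta\cdot\nabla+a)$. We write
$a_\lambda=Wb_\lambda W$, where $b_\lambda:=a_\lambda/V$, and $b_\lambda:=0$ where
$V=0$. The family $b_\lambda\in L^\infty$ is holomorphic across
$\partial\D\setminus\{\pm i\}$.

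Let $\ell:=3R$ and $\zeta:=\xi+\mu\eta$. Let $G^\pm_\mu$ be the Fourier multipliers
with symbols
\begin{align*}
  g^-_\mu:=\mathbf 1_{\{\eta<0\}}\int_0^\ell e^{-is\zeta}\,ds,\qquad
  g^+_\mu:=-\mathbf 1_{\{\eta>0\}}\int_0^\ell e^{is\zeta}\,ds.
\end{align*}
Both integrands have modulus at most one. The operator $G_\mu^-$ integrates forward
in $x$, and $G^+_\mu$ integrates backward. Set $G_\mu:=G^-_\mu+G^+_\mu$. We have
\begin{align*}
  i\zeta(g^-_\mu+g^+_\mu)
  =1-\mathbf 1_{\{\eta<0\}}e^{-i\ell\zeta}-\mathbf 1_{\{\eta>0\}}e^{i\ell\zeta}.
\end{align*}
The last two terms are multipliers in $y$ alone, composed with translations by
$\pm\ell$ in $x$. Therefore, for every $w\in H^{-1}(\R^2)$ supported in
$\overline B$,
\begin{align}\label{eq:inverse}
  L_\mu G_\mu w=G_\mu L_\mu w=w\quad\text{ in the strip }\Sigma:=\{|x|<2R\}.
\end{align}
On $L^2(\R^2;\C^n)$ we consider the operators $Q^\pm_\mu:=WG^\pm_\mu W$ and
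\begin{align*}
  M_\lambda:=(\Id+Q^-_\mu b_\lambda)(\Id+Q^+_\mu b_\lambda),\qquad
  N_\lambda:=Q^-_\mu b_\lambda Q^+_\mu b_\lambda.
\end{align*}
They do not depend on a choice of $\mu_0$, and
\begin{align}\label{eq:factor}
  \Id+WG_\mu Wb_\lambda=M_\lambda-N_\lambda.
\end{align}

\begin{lemma}\label{lem:volterra}
Let $\lambda_0\in\partial\D\setminus\{\pm i\}$, and suppose that
$\mu_0:=\mu(\lambda_0)$ is good. For $\lambda\in\D\cup\{\lambda_0\}$ the following
statements hold.
\begin{enumerate}
\item[(a)] $G^\pm_\mu:\HH^{-\sigma}\to\HH^\sigma$ is bounded.
\item[(b)] $M_\lambda$ is invertible.
\item[(c)] $N_\lambda$ is a Hilbert--Schmidt operator.
\end{enumerate}
The families $G^\pm_\mu$, $M_\lambda^{-1}$ and $N_\lambda$ are holomorphic in $\D$,
the last one in the Hilbert--Schmidt norm. Let $\lambda\to\lambda_0$
nontangentially. Then $G^\pm_\mu$, its adjoint and $M_\lambda^{-1}$ stay bounded and
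converge strongly to their values at $\lambda_0$, and
$N_\lambda\to N_{\lambda_0}$ in the Hilbert--Schmidt norm.
\end{lemma}
\begin{proof}
Let $\lambda$ range over a compact subset of $\D$, or over a small Stolz angle at
$\lambda_0$ including its vertex. In both cases $b_\lambda$ is uniformly bounded and
$|\mu-\mu_0|\lesssim\Im\mu$. Since $\Im\mu\,|\eta|\le|\zeta|$, we obtain
\begin{align}\label{eq:cone}
  |\xi+\mu_0\eta|\le|\zeta|+|\mu-\mu_0|\,|\eta|\lesssim|\zeta|,\qquad
  |g^\pm_\mu|\lesssim(1+|\zeta|)^{-1}\lesssim\omega^{-1}.
\end{align}
This proves (a) with a uniform bound, because $2\sigma<1$. The symbols are
holomorphic in $\mu$ and converge pointwise as $\mu\to\mu_0$. The remaining claims
on $G_\mu^\pm$ follow by dominated convergence. By Lemma~\ref{lem:good}, they carry
over to $Q^\pm_\mu$.

For (b), let $\tau\ge1$. The operator $e^{-\tau x}G^-_\mu e^{\tau x}$ has the symbol
$\mathbf 1_{\{\eta<0\}}\int_0^\ell e^{-s(\tau+i\zeta)}ds$. For $\eta<0$ we have
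$\Re(i\zeta)\ge0$, so this symbol has modulus at most $2/\max(\tau,|\zeta|)$. By
\eqref{eq:cone}, its norm from $\HH^{-\sigma}$ to $\HH^\sigma$ is
$\lesssim\tau^{2\sigma-1}$. Fix $\tau$ so large that
\begin{align*}
  \|e^{-\tau x}Q^-_\mu b_\lambda e^{\tau x}\|_{L^2\to L^2}\le1/2
\end{align*}
uniformly in $\lambda$. Only the values of $e^{\pm\tau x}$ on $B$ matter here, so
this conjugation is a similarity. A Neumann series shows that
$\Id+Q^-_\mu b_\lambda$ has a uniformly bounded inverse. The same holds for
$\Id+Q^+_\mu b_\lambda$, with $\tau$ replaced by $-\tau$. Holomorphy and strong
convergence of the inverses follow from the resolvent identity.

For (c), note that $N_\lambda=W(G^-_\mu a_\lambda G^+_\mu)Wb_\lambda$. In Fourier
variables, the middle factor is an integral operator whose kernel is a constant
times
\begin{align*}
  g^-_\mu(\xi,\eta)\,\widehat a_\lambda(\xi-\xi',\eta-\eta')\,g^+_\mu(\xi',\eta').
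\end{align*}
By \eqref{eq:cone}, its squared Hilbert--Schmidt norm from $\HH^{-\sigma}$ to
$\HH^\sigma$ is bounded by a constant times
\begin{align*}
  \int_{\eta<0<\eta'}\omega(\xi,\eta)^{2\sigma-2}\,\omega(\xi',\eta')^{2\sigma-2}\,
  |\widehat a_\lambda(\xi-\xi',\eta-\eta')|^2\,d\xi\,d\eta\,d\xi'\,d\eta'.
\end{align*}
Fix $(\xi'',\eta''):=(\xi-\xi',\eta-\eta')$. Since $2\sigma-2<-1$, the integral of
the two weights with respect to $\xi'$ is
$\lesssim\omega(\xi'',\eta'')^{2\sigma-2}$. The variable $\eta'$ ranges over an
interval of length at most $|\eta''|$. Hence the integral is
$\lesssim\mathcal E(\mu_0)$. The kernels converge pointwise and have a majorant which
does not depend on $\lambda$. Dominated convergence gives convergence in the
Hilbert--Schmidt norm. Finally, $N_\lambda$ is holomorphic in the operator norm and
locally bounded in the Hilbert--Schmidt norm, so it is holomorphic in the latter.
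\end{proof}

%---------------------------------------------------------------------
\subsection{Spectral formulation and main results}
%---------------------------------------------------------------------
We first consider a linear problem. Let $m\ge1$ and
\begin{align*}
  f(z,\theta)=\sum_{|k|\le m}f_k(z)e^{ik\varphi},\qquad
  f_k\in L^2(\R^2;\C^n),\quad f_k=0\text{ outside }B.
\end{align*}
This covers sums of tensor fields of order at most $m$. Let $u^f$ solve
\begin{align}\label{eq:source}
  \theta\cdot\nabla u^f+a\,u^f=f
\end{align}
along lines, with $u^f=0$ before the line enters $B$. The value of $u^f$ after the
line has left $B$ is the attenuated transform $\II_af$. Put
\begin{align*}
  F_\lambda:=\frac{2}{1+\lambda^2}\sum_{|k|\le m}f_k\lambda^{k+m}.
\end{align*}
For $\lambda=e^{i\varphi}\neq\pm i$, the function
$v=\lambda^{m-1}u^f(\cdot,\theta)$ satisfies
\begin{align}\label{eq:spectral}
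  L_\mu v+a_\lambda v=F_\lambda\quad\text{ in }\R^2.
\end{align}
We will solve this equation for $\lambda\in\D$ in the space
\begin{align*}
  \mathcal V:=\{v\in W^{1,4/3}(\R^2;\C^n)\,:\,v=0\text{ outside }B\}\subset L^4.
\end{align*}

\begin{theorem}\label{thm:linear}
Let $E$ be a set of admissible directions of positive measure. Suppose that, for
every $\theta\in E$, $\II_af=0$ on almost every line of direction $\theta$. Then
there are $p_k\in\mathcal V$ such that
\begin{align*}
  u^f(z,\theta)=\sum_{|k|\le m-1}p_k(z)e^{ik\varphi}
  \quad\text{ for almost all }(z,\theta)\in\R^2\times S^1.
\end{align*}
In particular, if $m=1$, then $f=\theta\cdot\nabla p_0+ap_0$. If $f$ does not depend
on $\theta$, then $f=0$.
\end{theorem}
\begin{proof}
Lemma~\ref{lem:family} below provides solutions $v_\lambda\in\mathcal V$ of
\eqref{eq:spectral} which are holomorphic in $\lambda\in\D$. By
Lemma~\ref{lem:hardy}, for almost every $z$ the function
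$e^{i(m-1)\varphi}u^f(z,\cdot)$ is square integrable, has no Fourier coefficients
of negative index, and has the Poisson integral $v_\lambda(z)$. Thus $u^f(z,\cdot)$
has no modes $k<-(m-1)$. The reflection $y\mapsto-y$ preserves all hypotheses and
replaces $\varphi$ by $-\varphi$. Hence there are no modes $k>m-1$ either. It
follows that $v_\lambda=\sum_kp_k\lambda^{k+m-1}$. Each $p_k$ is a linear combination
of finitely many $v_\lambda$, so $p_k\in\mathcal V$.

If $f$ does not depend on $\theta$, take $m=1$ and compare coefficients in
\eqref{eq:source}. This gives $\nabla p_0+Ap_0=0$ and $f=\Phi p_0$. The first
equation, solved along horizontal lines, yields $p_0=0$.
\end{proof}

We can now solve the nonlinear problem.

\begin{theorem}\label{thm:main}
Let $(A^1,\Phi^1)$ and $(A^2,\Phi^2)$ be complex matrix pairs in $L^2$ which vanish
outside $B$. Let $E$ be a set of directions of positive measure which are
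admissible for both pairs. Suppose that, for every $\theta\in E$, $S^1=S^2$ on
almost every line of direction $\theta$. Then \eqref{eq:gauge} holds for a matrix
function $g$ with $g,g^{-1}\in L^\infty(\R^2)$ and $g-\Id\in H^1(\R^2)$. If
$A^1=A^2=0$, then $\Phi^1=\Phi^2$.
\end{theorem}
\begin{proof}
We use the standard pseudo-linearization, cf.~\cite{PSU,PS}. The function
$u:=U^1(U^2)^{-1}-\Id$ satisfies
\begin{align*}
  \theta\cdot\nabla u+(a^1u-ua^2)=a^2-a^1,
\end{align*}
and it vanishes before a line enters $B$. This is \eqref{eq:source} on
$\C^{n\times n}\cong\C^{n^2}$ with $m=1$. The directions in $E$ are admissible for
the attenuation $u\mapsto a^1u-ua^2$. For these directions, the attenuated
transform is $S^1(S^2)^{-1}-\Id=0$.

By Theorem~\ref{thm:linear}, $U^1(U^2)^{-1}=g(z)$ for almost all $(z,\theta)$, where
$g-\Id\in W^{1,4/3}$ vanishes outside $B$. Thus
$\theta\cdot\nabla g=ga^2-a^1g$ for almost every $\theta$. Comparing the
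coefficients of $1,\theta_1,\theta_2$ gives \eqref{eq:gauge}. For $\theta\in E$, the
matrices $U^j(\cdot,\theta)$ and their inverses are essentially bounded, by
\eqref{eq:adm} and Gronwall's lemma. Hence $g$ and $g^{-1}$ are bounded, and
$\nabla g\in L^2$ by \eqref{eq:gauge}. If $A^1=A^2=0$, then $\nabla g=0$ and $g=\Id$.
\end{proof}

%=====================================================================
\section{Technical results}\label{sec:technical}
%=====================================================================
We begin by passing from real to complex directions.

\begin{lemma}\label{lem:family}
Under the assumptions of Theorem~\ref{thm:linear}, equation~\eqref{eq:spectral} has
a solution $v_\lambda\in\mathcal V$ for every $\lambda\in\D$, and
$\lambda\mapsto v_\lambda$ is holomorphic with values in $L^2$.
\end{lemma}
\begin{proof}
We shrink $E$, keeping its measure positive, so that \eqref{eq:adm} holds on $E$
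with one exponent $r$. By Lemma~\ref{lem:good}, we may also assume that
$\pm i\notin E$ and that all slopes $\mu(\lambda_0)$, $\lambda_0\in E$, are good.

Fix an open disc $B_0\subset\Sigma\setminus\overline B$. For $\lambda\in\D\cup E$
and $(h,c)\in\XX:=L^2(\R^2;\C^n)\oplus\C$, define
\begin{align*}
  w_\lambda(h,c):=G_\mu(cF_\lambda-Wb_\lambda h),\qquad
  T_\lambda(h,c):=\bigl(h-Ww_\lambda(h,c),\;w_\lambda(h,c)|_{B_0}\bigr).
\end{align*}
By Lemmas~\ref{lem:good} and~\ref{lem:volterra}, $T_\lambda$ is bounded with values
in $L^2(\R^2)\oplus L^2(B_0)$, and it is holomorphic in $\D$. By \eqref{eq:factor},
its first component is $(M_\lambda-N_\lambda)h-cWG_\mu F_\lambda$.

\medskip
\noindent\textbf{Step 1: the kernel for $\lambda\in\D$.}
Let $T_\lambda(h,c)=0$ and $w:=w_\lambda(h,c)$. By \eqref{eq:inverse} and $h=Ww$,
\begin{align*}
  L_\mu w=cF_\lambda-Wb_\lambda h=cF_\lambda-a_\lambda w\quad\text{ in }\Sigma.
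\end{align*}
On the connected set $\Sigma\setminus\overline B$, the function $w$ is therefore
holomorphic in the variable $y-\mu x$. It vanishes on $B_0$, hence on all of
$\Sigma\setminus\overline B$. So $v:=\mathbf 1_Bw$ solves
$L_\mu v+a_\lambda v=cF_\lambda$ in $\R^2$. Since $W\in L^4$, we have
$L_\mu v\in L^{4/3}$, and $v\in\mathcal V$ by Theorem~\ref{thm:classical}(iv).

Suppose that $c=0$. For $k\ge0$, the functions $v_k:=(y-\mu x)^kv$ solve the same
homogeneous equation. By \eqref{eq:inverse}, $v_k=-G_\mu a_\lambda v_k$ in $\Sigma$.
Hence all functions $Wv_k=(y-\mu x)^kh$ lie in the kernel of $M_\lambda-N_\lambda$.
This operator is Fredholm by Lemma~\ref{lem:volterra}, and the functions are
linearly independent unless $h=0$. Thus $T_\lambda(\cdot,0)$ is injective. Its first
component is Fredholm, so it is bounded below.

\medskip
\noindent\textbf{Step 2: the kernel for $\lambda\in E$.}
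Let $v:=\lambda^{m-1}u^f(\cdot,\theta)$. It solves \eqref{eq:spectral}, and it
vanishes outside $B$ because $\II_af=0$. By \eqref{eq:adm} and Gronwall's lemma, on
almost every line of direction $\theta$ we have
$\sup|v|\lesssim\int|f|\,dt\lesssim(\int|f|^2dt)^{1/2}$. Using \eqref{eq:adm} once
more, we find $v,Wv\in L^2$. By \eqref{eq:inverse}, $v=w_\lambda(Wv,1)$ in $\Sigma$.
Hence $T_\lambda(Wv,1)=0$.

\medskip
\noindent\textbf{Step 3: continuation.}
Define
\begin{align*}
  K_\lambda(h,c):=\bigl(M_\lambda^{-1}N_\lambda h+cM_\lambda^{-1}WG_\mu F_\lambda,\;c\bigr),
  \qquad J_\lambda(h,c):=w_\lambda(h,c)|_{B_0}.
\end{align*}
Then $\ker T_\lambda=\ker(\Id-K_\lambda)\cap\ker J_\lambda$. Left multiplication by a
bounded, strongly convergent family preserves convergence in the Hilbert--Schmidt
norm. Lemma~\ref{lem:volterra} and Step~2 thus verify the assumptions of
Lemma~\ref{lem:privalov}. It follows that $\ker T_\lambda\neq\{0\}$ for every
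$\lambda\in\D$. By Step~1, this kernel is spanned by a vector $(h_\lambda,1)$, and
$v_\lambda:=\mathbf 1_Bw_\lambda(h_\lambda,1)\in\mathcal V$ solves
\eqref{eq:spectral}.

It remains to prove holomorphy. Let $\lambda_1\in\D$, and let $\Lambda$ be a bounded
left inverse of $T_{\lambda_1}(\cdot,0)$. Near $\lambda_1$ we have
$h_\lambda=-(\Lambda T_\lambda(\cdot,0))^{-1}\Lambda T_\lambda(0,1)$, which is
holomorphic.
\end{proof}

%---------------------------------------------------------------------
\subsection{Analysis of the boundary values}\label{sec:boundary}
%---------------------------------------------------------------------
Lemma~\ref{lem:family} gives no bound for $v_\lambda$ as $|\lambda|\to1$. We derive
one from the equation alone. This part of the proof does not use admissibility.

For a direction $\theta$ and $\eps>0$, let $\theta^\perp:=(-\theta_2,\theta_1)$ and
\begin{align*}
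  X:=\theta\cdot\nabla,\qquad Y:=\theta^\perp\cdot\nabla,\qquad
  \DD:=X+i\eps Y,\qquad\DDb:=X-i\eps Y.
\end{align*}
For $v\in\C^n$, put $\nu:=1+|v|^2$ and $\rho:=\log\nu$. Let $H=H(v)$ be the positive
Hermitian matrix associated with the Fubini--Study metric,
\begin{align*}
  |He|^2=\frac{|e|^2}{\nu}-\frac{|\dual ev|^2}{\nu^2},\qquad e\in\C^n.
\end{align*}
It depends continuously on $v$, and $\nu^{-1}\Id\le H\le\nu^{-1/2}\Id$.

\begin{lemma}\label{lem:log}
Let $v\in\mathcal V$ satisfy $\DD v+\tilde av=\tilde F$, where $\tilde a$ and
$\tilde F$ are in $L^2$ and vanish outside $B$. Set $\beta:=\dual{\DD v}{v}/\nu$. For
every $0\le\psi\in C_0^\infty(\R^2)$,
\begin{align}\label{eq:log}
  \int\psi\,|H\DDb v|^2\le\int\psi\,|H\DD v|^2+\int\rho\,\DD\DDb\psi
  +2\Re\int\beta\,\DDb\psi.
\end{align}
\end{lemma}
\begin{proof}
First let $v$ be any smooth function, and put $\delta:=\dual{v}{\DDb v}/\nu$. Then
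$\DD\rho=\beta+\delta$ and $\DDb\rho=\bar\beta+\bar\delta$. Differentiating, we obtain
\begin{align*}
  \DDb\delta&=\nu^{-1}\bigl(|\DDb v|^2+\dual{v}{\DD\DDb v}\bigr)-\delta(\bar\beta+\bar\delta),\\
  \DD\bar\beta&=\nu^{-1}\bigl(|\DD v|^2+\dual{v}{\DDb\DD v}\bigr)-\bar\beta(\beta+\delta).
\end{align*}
The difference of the right-hand sides is $|H\DDb v|^2-|H\DD v|^2$. Therefore
\begin{align*}
  \DD\DDb\rho=2\Re\DDb\beta+|H\DDb v|^2-|H\DD v|^2,
\end{align*}
and integration by parts gives \eqref{eq:log} with equality.

Now let $v$ be as in the statement. Denote by $\DD^{-1}:L^{4/3}\to L^4$ the Cauchy
transform. Write $\tilde a=a'+a''$ with $a'$ bounded, both terms vanishing outside
$B$, and $\|\DD^{-1}\|\,\|a''\|_{L^2}\le1/4$. Put $F':=\tilde F-a'v\in L^2$, so that
$v=\DD^{-1}(F'-a''v)$. Choose $a_j,F_j\in C_0^\infty(B)$ with $a_j\to a''$ and
$F_j\to F'$ in $L^2$. For large $j$, a Neumann series gives solutions $v_j\in L^4$ of
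\begin{align*}
  v_j=\DD^{-1}(F_j-a_jv_j).
\end{align*}
They are smooth by elliptic regularity. Moreover, $v_j\to v$ in $L^4$ and
$\nabla v_j\to\nabla v$ in $L^{4/3}$. After passing to a subsequence, both converge
almost everywhere. Let $\nu_j:=1+|v_j|^2$. The functions $\nu_j^{-1/2}$ and
$\nu_j^{-1/2}v_j$ are bounded by one, so
\begin{align*}
  \nu_j^{-1/2}\DD v_j=\nu_j^{-1/2}F_j-a_j\nu_j^{-1/2}v_j\longrightarrow\nu^{-1/2}\DD v
  \quad\text{ in }L^2.
\end{align*}
Also, $\rho$ is a Lipschitz function of $v$. Hence all terms on the right-hand side
of \eqref{eq:log} converge. Fatou's lemma applies to the left-hand side.
\end{proof}

\begin{lemma}\label{lem:hardy}
Let $v_\lambda\in\mathcal V$, $\lambda\in\D$, be solutions of \eqref{eq:spectral}
which are holomorphic with values in $L^2$. Then, for almost every $z$, the function
$\lambda\mapsto v_\lambda(z)$ belongs to the Hardy space $H^2(\D;\C^n)$ and has the
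boundary values $e^{i(m-1)\varphi}u^f(z,\theta)$.
\end{lemma}
\begin{proof}
The Taylor series of $v_\lambda$ converges absolutely in $L^2$ for $|\lambda|<1$.
For almost every $z$ it therefore defines a holomorphic function $v(z,\cdot)$ on
$\D$, which is zero if $z\notin B$. Write $\lambda=te^{i\varphi}$ with $1/2\le t<1$,
and set $v_t(z,\varphi):=v(z,te^{i\varphi})$ and $\eps:=(1-t^2)/(1+t^2)$. We have
\begin{align*}
  \kappa^{-1}(1,\mu)=\Bigl(\frac{\lambda+\lambda^{-1}}{2},\frac{\lambda-\lambda^{-1}}{2i}\Bigr)
  =\frac{1+t^2}{2t}\,(\theta+i\eps\theta^\perp).
\end{align*}
So \eqref{eq:spectral} takes the form $\DD v_t=\tilde F_t-\tilde a_tv_t$, where
\begin{align*}
  \tilde a_t:=A\cdot(\theta+i\eps\theta^\perp)+\frac{2t}{1+t^2}\,\Phi,\qquad
  \tilde F_t:=\frac{2t}{1+t^2}\sum_{|k|\le m}f_k\lambda^{k+m-1}.
\end{align*}
As $t\to1$, these functions converge pointwise to $a$ and $e^{i(m-1)\varphi}f$. They
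are dominated by a multiple of $V_1:=V+\sum_k|f_k|\in L^2$. We write $\rho_t$,
$\beta_t$ and $H_t$ for the quantities associated with $v_t$. Then
\begin{align}\label{eq:dom}
  |H_t\DD v_t|+|\beta_t|\lesssim V_1.
\end{align}

\medskip
\noindent\textbf{Step 1: a logarithmic bound.}
Apply \eqref{eq:log} with $\psi=1$ near $\overline B$. This gives
$\|H_t\DDb v_t\|_{L^2}\le\|H_t\DD v_t\|_{L^2}\lesssim1$. Hence
\begin{align}\label{eq:Z}
  Z_t:=H_t\,\eps Yv_t=\frac1{2i}\bigl(H_t\DD v_t-H_t\DDb v_t\bigr)
  \quad\text{ satisfies }\quad\|Z_t\|_{L^2(B)}\lesssim1,
\end{align}
uniformly in $t$ and $\varphi$. Next, let $s:=z\cdot\theta$ and take $\psi=4R^2-s^2$
near $\overline B$. There, $\DDb\psi=-2s$ and $\DD\DDb\psi=-2$. Since
\begin{align*}
  |H_t\DD v_t|^2-|H_t\DDb v_t|^2=4\Re\dual{H_t\DD v_t}{iZ_t}-4|Z_t|^2,
\end{align*}
inequality \eqref{eq:log} yields
\begin{align}\label{eq:rho}
  \int_B\rho_t\le2\Re\int_B\psi\,\dual{H_t\DD v_t}{iZ_t}-2\int_Bs\Re\beta_t\lesssim1.
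\end{align}
The function $\log(1+|v(z,\cdot)|^2)$ is subharmonic, so its circular means increase
with $t$. We integrate \eqref{eq:rho} over $\varphi$ and use monotone convergence.
For almost every $z$, these means are bounded. By Theorem~\ref{thm:classical}(ii),
there is a finite function $v_*$ such that $v_t\to v_*$ almost everywhere in
$\R^2\times S^1$. Put $q_*:=e^{i(m-1)\varphi}f-av_*$. By \eqref{eq:dom} and dominated
convergence,
\begin{align}\label{eq:strong}
  H_t\DD v_t\to H(v_*)q_*,\qquad
  \beta_t\to\beta_*:=\frac{\dual{q_*}{v_*}}{1+|v_*|^2}
  \qquad\text{ in }L^2(B\times S^1).
\end{align}

\medskip
\noindent\textbf{Step 2: the transversal derivative disappears.}
Let $\Xi$ be a continuous, compactly supported function on $\C^n$ whose values are
real-linear maps on $\C^n$. We claim that
\begin{align}\label{eq:weak}
  \Xi(v_t)\,\eps Yv_t\rightharpoonup0\quad\text{ weakly in }L^2(B\times S^1).
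\end{align}
Choose $\chi\in C^1_0(\C^n;\C^n)$ with $\chi(v)=v$ near the support of $\Xi$. Since
$|\eps Yv_t|\le(1+|v_t|^2)|Z_t|$, the functions $\eps Y\chi(v_t)$ are bounded in $L^2$
by \eqref{eq:Z}. They tend to zero as distributions, because $\chi$ is bounded and
$\eps\to0$. Hence they tend to zero weakly. Now
$\Xi(v_t)\eps Yv_t=\Xi(v_t)\eps Y\chi(v_t)$, and $\Xi(v_t)$ converges boundedly almost
everywhere. This proves \eqref{eq:weak}.

Take $\Xi=\phi H$ with a scalar cutoff $\phi$. Then every weak limit point $Z_*$ of
$Z_t$ satisfies $\phi(v_*)Z_*=0$. As $\phi$ is arbitrary and $v_*$ is finite almost
everywhere, we conclude that
\begin{align}\label{eq:Zweak}
  Z_t\rightharpoonup0\quad\text{ weakly in }L^2(B\times S^1).
\end{align}

\medskip
\noindent\textbf{Step 3: identification of $v_*$.}
Let $\chi$ be any compactly supported $C^1$ function on $\C^n$, with real
differential $d\chi$. The chain rule gives
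$X\chi(v_t)=d\chi(v_t)[\DD v_t-i\eps Yv_t]$. By \eqref{eq:weak} and dominated
convergence,
\begin{align}\label{eq:renorm}
  X\chi(v_*)=d\chi(v_*)[q_*]
\end{align}
as distributions on $\R^2\times S^1$. We use this for the functions
$\chi_j(v):=(\phi_j(v)v,\phi_j(v))$, $j=1,2,\dots$, where
$0\le\phi_j\in C_0^1(\C^n)$ and $\phi_j(v)=1$ for $|v|\le j$. By Fubini's theorem, on
almost every line all $\chi_j(v_*)$ have absolutely continuous representatives which
satisfy \eqref{eq:renorm}.

Fix such a line, and let $\tilde v:=e^{i(m-1)\varphi}u^f$ on it. Choose
$j>\sup|\tilde v|$, and denote the representative of $\chi_j(v_*)$ by
$(\alpha,\alpha_0)$. Before the line enters $B$, we have $v_*=0$ and $\alpha_0=1$.
Consider the maximal initial half-line on which $\alpha_0>0$. There
$v_*=\alpha/\alpha_0$ is locally absolutely continuous, and the quotient rule gives
$Xv_*=q_*$. This is the linear equation solved by $\tilde v$. Thus $v_*=\tilde v$ and
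$\alpha_0=1$ on that half-line. By continuity of $\alpha_0$, the half-line is the
whole line. We have shown that
\begin{align*}
  v_*=e^{i(m-1)\varphi}u^f\quad\text{ almost everywhere in }\R^2\times S^1.
\end{align*}

\medskip
\noindent\textbf{Step 4: the Hardy bound.}
By Step~3, $\rho_*:=\log(1+|v_*|^2)$ is absolutely continuous on almost every line,
vanishes outside $B$, and satisfies $X\rho_*=2\Re\beta_*$. We integrate the first
inequality in \eqref{eq:rho} over $\varphi$ and use \eqref{eq:strong} and
\eqref{eq:Zweak}. This gives
\begin{align*}
  \limsup_{t\to1}\int_{B\times S^1}\rho_t\le-\int_{B\times S^1}s\,X\rho_*
  =\int_{B\times S^1}\rho_*<\infty.
\end{align*}
Since $0\le\rho_t\to\rho_*$ almost everywhere, the lemmas of Fatou and Scheff\'e show
that $\rho_t\to\rho_*$ in $L^1(B\times S^1)$. Along a sequence $t\to1$, we thus have
$\rho_t(z,\cdot)\to\rho_*(z,\cdot)$ in $L^1(S^1)$ for almost every $z$. Denote the
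Poisson integral by $\mathcal P$. Subharmonicity gives
$\log(1+|v(z,\lambda)|^2)\le\mathcal P[\rho_*(z,\cdot)](\lambda)$, and Jensen's
inequality yields
\begin{align*}
  1+|v(z,\lambda)|^2\le\mathcal P\bigl[1+|u^f(z,\cdot)|^2\bigr](\lambda),
  \qquad\lambda\in\D.
\end{align*}
Finally, let $d$ be as in Lemma~\ref{lem:angular}. For $z\in B$, Gronwall's lemma
shows that $|u^f|\le de^d\le e^{2d}$. Hence $u^f(z,\cdot)\in L^2(S^1)$ for almost
every $z$, and the circular means of $|v(z,\cdot)|^2$ are bounded.
\end{proof}

%=====================================================================
\section{Examples}\label{sec:examples}
%=====================================================================

\subsection{Bounded and fractional Sobolev coefficients}

\begin{corollary}\label{cor:plane}
Let $s>0$. If the coefficients have entries in $L^\infty(\R^2)+H^s(\R^2)$, then
Theorems~\ref{thm:linear} and~\ref{thm:main} hold for every set $E$ of directions of
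positive measure.
\end{corollary}
\begin{proof}
We show that almost every direction is admissible. Using a cutoff, it suffices to
verify \eqref{eq:adm} for $V=|w|$, where $w\in H^s(\R^2)$ has compact support and
$0<s<1$. We have $w\in L^q$ for $q:=2/(1-s)>2$. Choose $p\in(2,q)$ and define $r>1$
by $1/p+(r-1)/q=1/2$. Then $2r<q$, so $V^r\in L^2$. Interpolation between $L^2$ and
$L^q$ gives $\|w(\cdot+h)-w\|_{L^p}\lesssim|h|^\delta$ for some $\delta>0$. By
H\"older's inequality,
\begin{align*}
  \|V^r(\cdot+h)-V^r\|_{L^2}
  \lesssim\|w(\cdot+h)-w\|_{L^p}\,\|w\|_{L^q}^{r-1}\lesssim|h|^\delta.
\end{align*}
Hence $V^r\in H^{\delta/2}(\R^2)$. The Radon transform maps compactly supported
functions in this space to $L^2(S^1;H^{(1+\delta)/2}(\R))$, see
\cite[Section~II.5]{Natterer}. Since $H^{(1+\delta)/2}(\R)\subset L^\infty(\R)$,
condition \eqref{eq:adm} holds for almost every $\theta$.
\end{proof}

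The corollary covers bounded coefficients of any size with arbitrary jumps. It also
covers unbounded ones, such as those with singularities $|z-z_0|^{-\gamma}$,
$\gamma<1$.

\subsection{Higher dimensions}
In $\R^d$ the transform is defined as before, with
$a=\sum_{j=1}^dA_j\theta_j+\Phi$ and a ball $B$.

\begin{corollary}\label{cor:higher}
Let $d\ge3$ and $s>0$. Let $A^1,A^2\in L^\infty(\R^d)$ and
$\Phi^1,\Phi^2\in L^\infty(\R^d)+H^s(\R^d)$ vanish outside $B$. Let
$E\subset S^{d-1}$ have positive measure. Suppose that, for every $\theta\in E$,
$S^1=S^2$ on almost every line of direction $\theta$. Then \eqref{eq:gauge} holds with
$g$ and $g^{-1}$ Lipschitz continuous.
\end{corollary}
\begin{proof}
Put $\Gamma_\theta:=U^1(\cdot,\theta)U^2(\cdot,\theta)^{-1}$. Let $\Pi$ be a
two-dimensional subspace such that $E\cap\Pi$ has positive length. By Fubini's
theorem, Corollary~\ref{cor:plane} applies in almost every plane parallel to $\Pi$.
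The proof of Theorem~\ref{thm:main} then shows that $\Gamma_\theta$ is the same
function for almost all unit vectors $\theta\in\Pi$. In each of these planes it
satisfies \eqref{eq:gauge}. By Gronwall's lemma, this function and its inverse are
bounded in terms of $R$ and $\|A^j\|_{L^\infty}$.

The uniform measure on pairs $(\theta,\theta')\in S^{d-1}\times S^{d-1}$ has the same
null sets as the measure obtained by first choosing $\Pi$ uniformly, and then
choosing two directions in $\Pi$ uniformly. Hence $\Gamma_\theta=\Gamma_{\theta'}$ for
almost all $(\theta,\theta')\in E\times E$. So there is a bounded function $g$, with
bounded inverse and equal to $\Id$ outside $B$, such that $\Gamma_\theta=g$ for almost
every $\theta\in E$. For these directions, $\theta\cdot\nabla g=ga^2-a^1g$ as
distributions. Both sides are affine in $\theta$, and a subset of $S^{d-1}$ of positive
measure lies in no affine hyperplane. This gives \eqref{eq:gauge}, and hence the
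Lipschitz bounds.
\end{proof}

\subsection{Non-uniqueness below $L^2$}
Let $d\ge2$, $A=0$ and
\begin{align*}
  \Phi(z):=2i\,(1-|z|^2)^{-1/2}\,\Id\quad\text{ for }|z|<1,\qquad
  \Phi(z):=0\quad\text{ otherwise}.
\end{align*}
On a chord of the unit ball of length $2h$, we have the classical identity
$\int_{-h}^h(h^2-t^2)^{-1/2}dt=\pi$. Hence $S=e^{-2\pi i}\Id=\Id$ on all chords, and
$(0,\Phi)$ has the same transform as the zero pair. The two pairs do not satisfy
\eqref{eq:gauge}. The field $\Phi$ belongs to $L^p$ for every $p<2$. Its Fourier
transform is a multiple of $|k|^{-(d-1)/2}J_{(d-1)/2}(|k|)=O(|k|^{-d/2})$, with $J$ the
Bessel function. So $\Phi\in H^s$ for every $s<0$. Thus the Sobolev threshold $s=0$
for the nonlinear problem in Corollaries~\ref{cor:plane} and~\ref{cor:higher} cannot be
lowered.

At $s=0$, Theorem~\ref{thm:main} requires a set of admissible directions of positive
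measure. This is a real restriction. Let $O_j$ be open neighborhoods of a compact
Besicovitch set, with areas at most $2^{-j}$. Then $V=\sum_j\mathbf 1_{O_j}$ belongs to
every $L^p$ with $p<\infty$, but it has no admissible direction. Our argument does not
decide uniqueness for complex coefficients of this kind.

\end{document}
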